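# A Smooth Model for the Arrival Time of the Level Set Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension, the arrival time $u$ of a mean-convex level set flow agrees with a $C^\infty$ function up to an error $O(|\nabla u|^{2-\epsilon})$. A second $C^\infty$ function is comparable to $|\nabla u|^2$ up to arbitrarily small powers. No assumption is made on the singularities. It follows that the Łojasiewicz inequality conjectured by Colding and Minicozzi holds at every singular point, up to an error that vanishes there to infinite order.

## 1. Introduction

Let $\Sigma_0\subset\mathbb R^n$, $n\ge2$, be a closed, connected, smoothly embedded hypersurface with positive mean curvature, and let $\Omega$ be the domain it bounds. Its mean curvature flow moves inward, continues uniquely through singularities, and passes through each point $x\in\Omega$ at exactly one time $u(x)$. By [ES] and [CGG], the **arrival time** $u$ is the viscosity solution of

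$$\mathcal Mu:=a(\nabla u)\cdot\nabla^2u+1=0,\qquad a(p)=\mathrm I-\frac{p\otimes p}{|p|^2},\tag{1.1}$$

that vanishes on $\Sigma_0$. At a regular point, the mean curvature of $\Sigma_t=\{u=t\}$ is $H=|\nabla u|^{-1}$.

White [W1, W2] showed that all tangent flows at singular points are round spheres or cylinders. Haslhofer and Kleiner [HK] bounded all derivatives of the curvature in terms of $H$. Colding and Minicozzi [CM1] proved that $u$ is $C^{1,1}$ and twice differentiable, and that its critical points are the singular points of the flow. They also showed that $u$ is $C^2$ only in very special cases [CM2].

Nevertheless, they proposed that $u$ behaves like an analytic function. In particular, they conjectured [CM3, Conjecture 1.4] that near each critical point $p$ there is a **Łojasiewicz inequality**

$$|u-u(p)|^\theta\le C|\nabla u|\qquad\text{for some }\theta<1.\tag{1.2}$$

This bounds the rate of curvature blow-up both before and after the singular time.

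For flows whose singular points are round points or necks (cylinders with a one-dimensional axis), Guo [G] proved that (1.2) holds with $\theta=\frac12$ exactly when $u$ is $C^2$ near $p$. Fang, Han and Wang [FHW] recently proved (1.2) at all round points and necks.

Less is known for axes of higher dimension. Sun, Wang and Xue [SWX] obtained asymptotic expansions and placed the degenerate cylindrical points in $C^{2,\alpha}$ submanifolds. Directional gradient estimates appear in [FHW]. For generic initial data, all singularities are spherical or nondegenerate [DHS]. For a given flow, however, a singular point may be degenerate in some directions only, and it is not known whether singular points of other types can accumulate at it.

Our main theorem covers all of these situations. It says that the failure of $u$ to be smooth is essentially quadratic in $\nabla u$.

**Theorem 1.1.** *There exist $f,g\in C^\infty(\Omega)$ such that, for every $\epsilon\in(0,1)$,*

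$$|u-f|\le C_\epsilon|\nabla u|^{2-\epsilon},\qquad C_\epsilon^{-1}|\nabla u|^{2+\epsilon}\le g\le C_\epsilon|\nabla u|^{2-\epsilon}\qquad\text{on }\Omega.\tag{1.3}$$

*Moreover, $|\nabla f|\le C_\epsilon|\nabla u|^{1-\epsilon}$.*

The estimates are uniform over all strata of the singular set and over all regular points. Every singular point is a critical point of $f$, and its singular time is the corresponding critical value. One cannot take $\epsilon=0$ (Remark 4.3).

Theorem 1.1 gives the conjectured inequality to infinite order.

**Theorem 1.2.** *For every singular point $p$ there exist $\theta\in(0,1)$ and $C>0$ such that, for every $N$,*

$$|u(x)-u(p)|^\theta\le C|\nabla u(x)|+C_N|x-p|^N\qquad\text{near }p.\tag{1.4}$$

The exponent does not depend on $N$. Any polynomial lower bound removes the error term.

**Theorem 1.3.** *Let $p$ be a singular point and $T=u(p)$. Suppose that for some $M,c>0$,*

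$$|u(x)-T|+|\nabla u(x)|\ge c|x-p|^M\qquad\text{near }p.\tag{1.5}$$

*Then (1.2) holds, and $p$ is an isolated singular point. Moreover, there is a rational number $\theta_p\in[\frac12,1)$ such that, for small $\varrho>0$,*

$$\max_{\Sigma_t\cap\bar B_\varrho(p)}H=(T-t)^{-\theta_p+o(1)}\qquad\text{as }t\nearrow T.$$

Condition (1.5) holds, for example, if the flow shrinks to $p$ at some polynomial rate. It also holds if the Taylor series of $f$ at $p$ has an algebraically isolated critical point.

We do not remove the error term in (1.4) in general. The full conjecture and the finiteness of the set of singular times therefore remain open for $n\ge4$.

The proof draws on several earlier ideas.

- The classification of ancient cylindrical flows by Bamler and Lai [BL2] is an essential input.
- Expansions of arbitrary order near a cylinder were developed in [BL1]. For the Stefan problem, $C^\infty$ expansions at singular points were obtained in [FRS].
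- Our compactness arguments are variants of Simon's three-annulus method [Si].
- Lemma 3.2 is analogous to the transformation theorem of [CJN]. Perturbations that are linear along the axis are used in [Sz] and [DHS] to remove degenerate singularities.

In Section 2 we compare $u$ with its translates and with its reflections through points. This gives a curvature bound in a wide backward region around every nearly critical point. In Section 3 we construct an $n$-parameter family of formal perturbations of $u$, valid in all these regions at once, and find the member that is singular at a prescribed point. In Section 4 we compare the resulting polynomials with each other and with $u$, glue them into $f$ and $g$, and deduce Theorems 1.2 and 1.3.

## 2. Translations, Reflections and Curvature

The goals of this section are Proposition 2.6 and Corollary 2.7. Constants may depend on the flow. We write

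$$\rho=|\nabla u|,\qquad\mathcal R=\{\rho>0\},\qquad u_x(\xi)=u(x+\xi)-u(x).$$

Once a base point $x$ is chosen, we identify $\xi$ with $x+\xi$. On $\{u_x<0\}$ we put

$$r=\sqrt{-u_x(\xi)},\qquad R=|\xi|/r.$$

Thus $r^2$ is the time remaining until $u(x)$, and $R$ is the distance from $x$ in self-similar units.

### 2.1. Limit Functions

We use the following known results.

**Theorem 2.1.**

1. *The function $u$ is $C^{1,1}$, twice differentiable in $\Omega$, and smooth on $\mathcal R$. At a critical point its Hessian is $-\pi/m$, where $\pi$ is an orthogonal projection of rank $m+1\ge2$.*

2. *On $\mathcal R$ we have $|\nabla^ju|\le C_j\rho^{2-j}$ for all $j\ge2$.*

3. *Suppose $r_i\to0$ and $\rho(x_i)/r_i\to0$. A subsequence of $r_i^{-2}u_{x_i}(r_i\,\cdot)$ converges in $C^1_{loc}(\mathbb R^n)$ to a function $v\le0$, and the convergence is smooth on $\{v<0\}$. In suitable orthonormal coordinates $\xi=(\xi',\xi'')\in\mathbb R^{m+1}\times\mathbb R^{n-m-1}$, with $m\ge1$, the following hold.*
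   - *The function $v$ is independent of $\xi''$ and even in each coordinate.*
   - *Its negative level sets in $\mathbb R^{m+1}$ are closed and strictly convex.*
   - *Both $v$ and $\nabla v$ vanish exactly on $\{\xi'=0\}$, and $\nabla v=-(\xi',0)/m+o(|\xi'|)$.*
   - *Every blow-down limit of $v$ is a cylinder function $-|\pi\xi|^2/2m'$, with $\pi$ of rank $m'+1$.*

Part 1 is from [CM1]. Part 2 is the curvature estimate of [HK], written in terms of $u$.

In part 3, the compactness and structure theorems of [HK] show that $v$ is the arrival time of an ancient convex noncollapsed flow with a spherical or cylindrical blow-down. This flow is singular at the origin. By [BL2], it is therefore a sphere or an ancient oval, times a Euclidean factor, and the ovals have the stated reflection symmetries. The behavior near $\xi'=0$ is the convergence to a round point [H, GH].

We call these functions $v$, including the cylinder functions, **limit functions**. They also satisfy parts 1 and 2. Their base point is always the origin.

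### 2.2. The Linearized Equation

On $\mathcal R$, the linearization of (1.1) is

$$Lw=a(\nabla u)\cdot\nabla^2w-\frac2\rho\nabla^\top\rho\cdot\nabla w=(\Delta_{\Sigma_t}-\partial_t)w-\frac2\rho\nabla^\top\rho\cdot\nabla w.$$

Here $\nabla^\top$ is the gradient along $\Sigma_t$, and $\partial_t$ is the normal time derivative.

By Theorem 2.1(2), $L$ is uniformly parabolic, with controlled coefficients, on the backward parabolic cylinder of radius $c\rho(y)$ at $y$. "Interior estimates" will always refer to such cylinders or to smaller ones. They use no information from later times.

We have $Lu=-1$ and $L\partial_iu=0$. Applying the second identity to $\rho^2=\sum(\partial_iu)^2$ gives

$$L\rho=\rho|A|^2\ge\frac1{n\rho},\tag{2.1}$$

where $A$ is the second fundamental form. This compensates for the large drift where $\rho$ is small.

**Lemma 2.2.** *There are constants $K,C$ such that, for every base point and every $s>0$, the function*

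$$\Psi_s=\sqrt{1+|\xi|^2/s^2}-\frac{K\rho}{s+\rho}$$

*satisfies $s^2L\Psi_s\le C$ and $s|\nabla^\top\Psi_s|\le C$ on $\mathcal R$.*

*Let $\Psi$ be obtained by substituting $s=r$. Then $|\Psi-R|\le C$. For $\gamma\in\mathbb R$ and $\nu>0$, the function $E=r^\gamma e^{\nu\Psi}$ satisfies*

$$r^2LE\le\Big(\frac\gamma2+C(\nu+\nu^2)-\frac{\nu R}2\Big)E.\tag{2.2}$$

*The same holds for limit functions.*

*Proof.* Put $\zeta=\rho/s$. By (2.1) and $|\nabla\rho|\le C$,

$$s^2L\Psi_s\le n+\frac C\zeta-\frac K{n\zeta(1+\zeta)^2}+CK.$$

For large $K$, the right side is bounded above independently of $\zeta$. The gradient bound is immediate.

The function $r^2$ is constant on level sets, and $Lr^2=1$. Substituting $s=r$ therefore only adds the derivative of $\Psi_s$ with respect to $s^2$, which is at most $(C-R/2)/r^2$. The chain rule gives (2.2). ∎

We will use (2.2) through the following form of the maximum principle. Suppose $w/E$ attains a maximum $N$ at a point, among nearby points with the same or earlier time. Then $Lw\le N\,LE$ at that point.

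For a base point $x$, define a region and its moments by

$$D_s=\{s\le r\le2s,\ |\xi|\le2ns\},\qquad\Pi_sw=s^{-n}\int_{D_s}w\,(1,\xi/s)\,d\xi\in\mathbb R^{1+n}.$$

Let $\Pi_s^0w$ be the first component.

For a limit function $v$, the set $D_s$ has interior. Indeed, comparison with a shrinking sphere shows that $\{v\ge-s^2\}$ cannot contain $B_{\sqrt{2n}\,s}$. Put

$$\mathcal J_v=\operatorname{span}\{1,\ \partial_{\xi_i'}v,\ \xi''_j\}.$$

Its elements solve the linearized equation $L_vw=0$. For a cylinder function, they are the affine functions. The space $\mathcal J_v$ has two further properties.

- **(J1)** The map $\Pi_s:\mathcal J_v\to\mathbb R^{1+n}$ is an isomorphism. Its matrix is diagonal by parity. The diagonal entries are nonzero because symmetry and strict convexity give $\xi_i'\,\partial_{\xi_i'}v<0$ when $\xi_i'\ne0$.
- **(J2)** An element that is $o(|\xi|)$ at the origin along every ray with $\xi'\neq0$ is zero. This follows from the expansion of $\nabla v$.

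**Lemma 2.3.** *Let $v$ be a limit function and $s\ge0$. Suppose $L_vw=0$ on $\{r>s\}$ and $|w|\le C(1+r)^\gamma e^{\nu R}$.*

1. *If $\gamma<1$, then $w$ is constant.*
2. *If $\gamma<2$, then $w\in\mathcal J_v$.*
3. *If $\gamma<3$ and $w(-\xi)=-w(\xi)$, then $w\in\mathcal J_v$.*

*Proof.* First let $v$ be a cylinder function. Then $L_vw=0$ is the heat equation on the shrinking cylinder. Its separated solutions are

$$r^{l(l+m-1)/m}\,Y_l(\xi'/|\xi'|)\,\mathsf h_j(\xi'',t),$$

where $Y_l$ is a spherical harmonic of degree $l$ and $\mathsf h_j$ is a homogeneous heat polynomial of degree $j$. They form an orthogonal basis of the Gaussian $L^2$ space on each slice.

Such a solution has degree $l(l+m-1)/m+j$ and parity $(-1)^{l+j}$. Letting $r\to\infty$ shows that only degrees at most $\gamma$ occur in $w$. The solutions of degree less than $2$ are affine, and so are the odd solutions of degree less than $3$. This proves the lemma for cylinders.

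Now let $v$ be general. Choose $\gamma'>\gamma$ in $(0,1)$, $(1,2)$ or $(2,3)$, according to the case. For large $T$, use (J1) to subtract from $w$ an element of $\mathcal J_v$ so that the difference $w_T$ satisfies $\Pi_Tw_T=0$. In case 1, subtract only a constant and require only $\Pi^0_Tw_T=0$. In case 3, $w_T$ is still odd.

We claim that $w_T=0$ on $\{r\ge T\}$ for some $T$. Otherwise $|w_T|/(r^{\gamma'}e^{2\nu\Psi})$ attains a positive maximum on this set, at a point where $r=r_T$. By (2.2), $R$ is bounded at that point, independently of $T$.

Rescale by $r_T$, normalize, and let $T\to\infty$ along a sequence with $T/r_T\to s_\infty\in[0,1]$. Interior estimates give a nonzero solution on the part $\{r>s_\infty\}$ of a cylinder, bounded by $Cr^{\gamma'}e^{2\nu R}$. It is affine, and constant in case 1. If $s_\infty>0$, the moment condition forces it to vanish. If $s_\infty=0$, the bound near the origin does. This contradiction proves the claim.

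Finally, $r^{-k}e^{2\nu\Psi}$ is a supersolution for large $k$. Comparing $\pm w_T$ with arbitrarily small multiples of it gives $w_T=0$ on all of $\{r>s\}$. ∎

### 2.3. Differences of Solutions

The next lemma shows that the difference of two solutions cannot concentrate where the curvature is large. Its proof uses parallel hypersurfaces as a nonlinear substitute for (2.1).

**Lemma 2.4.** *Let $u_1,u_2$ be defined on $B_3$, each obtained from $u$ or from a limit function by an isometry, a parabolic rescaling and the addition of a constant. Put $w=u_1-u_2$ and $\delta=\operatorname{osc}_{B_2}w$. Let $0<\eta\le1$, and suppose that $Y=\bar B_2\cap\{|\nabla u_2|\ge\eta\}$ is nonempty. If $\delta$ is smaller than a fixed constant, then*

$$\operatorname{osc}_{B_1}w\le\operatorname{osc}_Yw+C(\eta+\sqrt\delta)\,\delta.\tag{2.3}$$

*Proof.* Assume $\delta>0$. Let $D=B_2\setminus Y$ and $l=K\delta\le1$, with $K$ to be chosen large. Fix a smooth $\phi$ with values in $[0,1]$, equal to $0$ on $B_1$ and to $1$ near $\partial B_2$. Consider

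$$\Phi(x,e)=u_1(x)-\delta\phi(x)-u_2(x+e),\qquad x\in\bar D,\quad|e|\le l.$$

We claim that no maximum point has $x\in D$.

Suppose one does. Then $x'=x+e$ minimizes $u_2$ on $\bar B_l(x)$. It is not a critical point, because the Hessian at a critical point is nonpositive and nonzero. Hence $x=x'+l\mathbf n$, where $\nabla u_2(x')=\rho'\mathbf n$ with $|\mathbf n|=1$ and $\rho'>0$.

The principal curvatures $\kappa_i$ of the level set at $x'$ are at most $1/l$, and their sum is $1/\rho'$. Consequently

$$l/n\le\rho'\le C,\qquad l|\kappa_i|\le C.$$

Also $\nabla u_1(x)=\rho'\mathbf n+\delta\nabla\phi(x)$, so $x$ is a regular point of $u_1$ when $K$ is large.

Let $e_i$ be a principal direction. Vary the maximum point along the curve

$$\sigma\mapsto\big(x+\sigma e_i,\ -l\mathbf n\cos(\vartheta\kappa_i\sigma)+le_i\sin(\vartheta\kappa_i\sigma)\big),$$

where the constant $\vartheta>0$ is so small that $\vartheta(1+l|\kappa_i|)\le1$. The second derivative test gives

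$$\nabla^2(u_1-\delta\phi)(e_i,e_i)\le-\rho'\kappa_i(1+\vartheta l\kappa_i)^2+\rho'l\vartheta^2\kappa_i^2\le-\rho'(\kappa_i+\vartheta l\kappa_i^2).$$

The sum of the right sides is at most $-1-\vartheta l/(n\rho')$. The unit normal of $u_1$ at $x$ differs from $\mathbf n$ by at most $C\delta/\rho'$. By (1.1), the sum of the left sides is therefore at least $-1-C\delta/\rho'$. For large $K$ this is a contradiction, which proves the claim.

On $\partial D$ we have $w-\delta\phi\le\max_Yw$. Hence

$$\sup_{B_1}w\le\max_Yw+l(\eta+Cl).$$

By interpolation, $|\nabla u_1|\le\eta+C\sqrt\delta$ on $D$. Exchanging $u_1$ and $u_2$ while keeping $D$ gives the corresponding lower bound, and (2.3) follows. ∎

We record a consequence. Suppose that two sequences $u_i,u_i'$ of such solutions, defined on exhausting balls, converge to the same limit function $v$. Suppose also that the functions

$$(u_i'-u_i)/\operatorname{osc}_{B_1}(u_i'-u_i)\tag{2.4}$$

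are locally uniformly bounded on $\mathbb R^n$. On compact subsets of $\{v<0\}$, they solve linear parabolic equations whose coefficients converge to those of $L_v$. A subsequence therefore converges there to a solution of $L_vw=0$. By (2.3) with small $\eta$, **this limit is not constant**.

**Lemma 2.5.** *If two limit functions satisfy $|v'-v|\le C(1+|\xi|)^\gamma$ with $\gamma<2$, then $v'=v$.*

*Proof.* Otherwise, let $\omega(l)=\operatorname{osc}_{B_l}(v'-v)$ and choose $\max(\gamma,1)<\gamma'<2$. There are $l_i\to\infty$ such that $l^{-\gamma'}\omega(l)$ attains its maximum over $[l_i,\infty)$ at $l_i$.

After rescaling by $l_i$ and passing to a subsequence, $v$ and $v'$ converge to the same cylinder function. The limit of (2.4) is even and grows at most like $|\xi|^{\gamma'}$. By Lemma 2.3 it is affine, hence constant. This is a contradiction. ∎

Fix $r_0>0$ so small that $\{\rho\le r_0\}$ has distance more than $4r_0$ from $\partial\Omega$.

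**Proposition 2.6.** *Let $0<\epsilon\le\frac12$, and suppose $\rho(x)+\rho(x')\le\bar\rho\le l\le r_0$. Then*

$$\sup_{B_l}|u_{x'}-u_x|\le C_\epsilon\big(|x-x'|\,l^{2-\epsilon}+\bar\rho^{\,1-\epsilon}l^{1+\epsilon}\big),\tag{2.5}$$

$$\sup_{\xi\in B_l}|u_x(\xi)-u_x(-\xi)|\le C_\epsilon\big(l^{3-\epsilon}+\bar\rho^{\,1-\epsilon}l^{1+\epsilon}\big).\tag{2.6}$$

*Proof.* We may assume $\bar\rho>0$. In either case, let $\omega(l)$ be the oscillation of the difference on $B_l$, and let $\mu(l)$ be the expression in parentheses. The difference vanishes at the origin, so it suffices to bound $\omega/\mu$ on $[\bar\rho,r_0]$.

Suppose its maximum tends to infinity along a sequence and is attained at $l_i$. Since $\omega(l)\le Cl^2$, we have $l_i/\bar\rho_i\to\infty$. Since $\omega\le C|x-x'|$ in the first case and $\omega\le C$ in the second, we also have $l_i\to0$.

Rescale by $l_i$. The two solutions converge to limit functions $v$ and $v'$. The normalized differences (2.4) are bounded on $B_\lambda$ by $\max(\lambda^{1+\epsilon},\lambda^\gamma)$, for each fixed $\lambda>0$ and large $i$. Here $\gamma=2-\epsilon$ in the first case and $\gamma=3-\epsilon$ in the second.

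In the first case $v=v'$ by Lemma 2.5. In the second case $v=v'$ because $v$ is even. The normalized differences thus converge to a nonconstant solution $w$, which is odd in the second case. Lemma 2.3 gives $w\in\mathcal J_v$. Since $|w|\le|\xi|^{1+\epsilon}$ near the origin, (J2) gives $w=0$, a contradiction. ∎

Write $\ell(r)=\log(1/r)$. When $\rho(x)$ is small, define $r_x\ge0$ by

$$\rho(x)=r_x\,\ell(r_x)^{-7},$$

with $r_x=0$ at critical points.

**Corollary 2.7.** *There is $r_1>0$ with the following property. If a point $y$ satisfies $r>0$, $r_x\le r\le2r_1$ and $R\le2\ell(r)^2$ relative to $x$, then*

$$r\,\ell(r)^{-7}\le\rho(y)\le Cr\,\ell(r)^2.\tag{2.7}$$

*Proof.* The upper bound holds because $\rho$ is Lipschitz. For the lower bound we may assume $\rho(y)\le r$.

The function $\xi\mapsto u(x+\xi)-u(y-\xi)$ equals $r^2$ at $0$ and $-r^2$ at $y-x$. Up to a constant, it is a sum of differences of the two kinds in Proposition 2.6. Take $\epsilon=\frac12$, $l=2r\ell(r)^2$ and $\bar\rho=\rho(x)+\rho(y)$. Then

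$$r^2\le C\big(l^{5/2}+\bar\rho^{\,1/2}l^{3/2}\big).$$

For small $r$, this gives $\bar\rho\ge cr\ell(r)^{-6}$. Since $\rho(x)\le r\ell(r)^{-7}$, the lower bound follows. ∎

## 3. Formal Solutions and Their Singular Points

This section leads to Proposition 3.5, which identifies the formal perturbation of $u$ that is singular at a prescribed point. We work on the **cones**

$$\mathcal K_x(s,r_*)=\{r>0,\ s\le r\le r_*,\ R\le\ell(r)^2\},\qquad r_x\le s<r_*\le r_1.$$

By Corollary 2.7 they consist of regular points. The **parabolic boundary** of a cone is the part where $r=r_*$ or $R=\ell(r)^2$. We take $r_1$ so small that $\ell(r_1)^2>4n$.

### 3.1. Linear Estimates

**Proposition 3.1.** *Let $\nu>0$, and let $[\gamma_1,\gamma_2]$ be contained in $(0,1)$ or in $(1,2)$. Let $\mu(r)=A_1r^{\gamma_1}+A_2r^{\gamma_2}$, with $A_1,A_2\ge0$ not both zero. Suppose $0<s\le r_*/2$, and that $w$ is smooth on $\mathcal K_x(s,r_*)$ with*

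- *$|Lw|\le r^{-2}\mu e^{\nu R}$ on the cone,*
- *$|w|\le\mu e^{\nu R}$ on its parabolic boundary,*
- *$|\Pi_sw|\le\mu(s)$. If $\gamma_2<1$, only $|\Pi^0_sw|\le\mu(s)$ is required.*

*Then $|w|\le C\mu e^{\nu R}$ on the cone, where $C=C(\nu,\gamma_1,\gamma_2)$.*

*Proof.* Otherwise $N_i=\max|w_i|/(\mu_ie^{\nu\Psi})\to\infty$ along a sequence. The maximum points are not on the parabolic boundary, so (2.2) shows that $R$ is bounded there. Let $r_i$ be the value of $r$ at these points.

For large $k$, comparison with a multiple of $\mu(r_*)(r_*/r)^ke^{\nu\Psi}$ gives $N_i\le C(r_*/r_i)^{k+2}$. Hence $r_*/r_i\to\infty$ and $r_i\to0$. Also $\rho(x_i)/r_i\le\ell(r_i)^{-7}\to0$.

Rescale by $r_i$, divide $w_i$ by $N_i\mu_i(r_i)$, and assume $s_i/r_i\to s_\infty\in[0,1]$. Interior estimates give a limit function $v$ and a nonzero solution of $L_vw=0$ on $\{r>s_\infty\}$, with

$$|w|\le C(r^{\gamma_1}+r^{\gamma_2})e^{\nu R}.$$

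By Lemma 2.3, $w\in\mathcal J_v$, and $w$ is constant if $\gamma_2<1$. If $s_\infty>0$, the moment condition and (J1) give $w=0$. If $s_\infty=0$, the bound near the origin and (J2) give $w=0$. Either way we have a contradiction. ∎

We also need a solution operator. Let $X_t$ be the diffusion generated by $L$, started at $y$ and killed when it leaves $\mathcal R$. It satisfies $u(X_t)=u(y)-t$. For a bounded smooth function $F$ on $\mathcal R$, put

$$\mathsf GF(y)=\mathbb E\int F(X_t)\,dt,$$

where the integral runs over the lifetime of the diffusion.

By the Markov property and interior regularity, $\mathsf GF$ is smooth and $L\mathsf GF=-F$. It is bounded, and it vanishes at times before the support of $F$. By Lemma 2.2 with base point $y$, the process $\exp(\Psi_s(X_t)-Ct/s^2)$ is a supermartingale. Therefore

$$\mathbb P\Big(\sup_{t\le4s^2}|X_t-y|\ge\lambda s\Big)\le Ce^{-\lambda}.\tag{3.1}$$

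Call a smooth function on $\mathcal R$ **moderate** if it and each of its derivatives are bounded by some power of $1/\rho$, times a constant. By Theorem 2.1, $u$ is moderate.

Fix a singular point $p$. The next lemma provides $n$ solutions that behave like linear functions at every nearly critical point close to $p$.

**Lemma 3.2.** *There are a closed ball $\mathcal N$ centered at $p$, a radius $r_2\le r_1$, and a bounded moderate map $h:\mathcal R\to\mathbb R^n$ with the following properties.*

1. *$Lh=0$ on an open set containing all the cones $\mathcal K_x(r_x,r_2)$, $x\in\mathcal N$.*
2. *For each $\epsilon\in(0,\frac14]$ there is $s_\epsilon>0$ such that, whenever $x\in\mathcal N$, $s>0$ and $r_x\le s\le s_\epsilon$,*

$$|c|+|b|\le s^{-1-\epsilon}|\Pi_s(c+b\cdot h)|\qquad\text{for all }(c,b)\in\mathbb R\times\mathbb R^n.\tag{3.2}$$

*Proof.* Let $v$ be the cylinder function given by $\nabla^2u(p)$. Choose a nonzero $\varphi\ge0$ in $C_c^\infty(\{v<-1\})$, even in each coordinate. For small $\varrho$ and base point $p$, put

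$$h_i=\mathsf G\big(\varrho^{-3}\varphi(\xi/\varrho)\,\xi_i\big),\qquad r_2=\varrho/2.$$

The source is $O(\varrho^{-2})$ and is supported in a time interval of length $O(\varrho^2)$. Thus $|h|\le C$, uniformly in $\varrho$. Interior estimates show that $h$ is moderate. Since $Lh=0$ where $u>u(p)-\varrho^2$, property 1 holds for a small ball $\mathcal N$.

Call a critical point $x$ near $p$ *bad* if $\Pi_s(c+b\cdot h)=O(s^{3/2})$ as $s\to0$, for some $(c,b)\ne0$.

*The point $p$ is not bad if $\varrho$ is small.* Otherwise take $\varrho\to0$, with corresponding functions $w=c+b\cdot h$ normalized by $|c|+|b|=1$. Apply Proposition 3.1 with $\mu=C(r/\varrho)^{5/4}$ and let $s\to0$. This gives $|w|\le C(r/\varrho)^{5/4}e^R$ on $\mathcal K_p(0,r_2)$.

After rescaling by $\varrho$, we obtain a bounded limit on the cylinder. It solves $L_vw=-\varphi\,b\cdot\xi$ and equals $c$ at early times. Project this equation onto the modes $1,\xi_1,\dots,\xi_n$ in Gaussian $L^2$. For $r<1$, the coefficient of $1$ is $c$, and the coefficient of $\xi_i$ is a positive multiple of $b_i$. The bound $Cr^{5/4}e^R$ forces all these coefficients to vanish, a contradiction. We now fix $\varrho$.

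*Failures of (3.2) accumulate only at bad points.* Suppose (3.2) fails for a fixed $\epsilon$, with $x_i\to x$, $s_i\to0$ and $|c_i|+|b_i|=1$. Apply Proposition 3.1 with

$$\mu=Cr^{3/2}+s_i^{\epsilon/2}r^{1+\epsilon/2}.$$

In the limit, $|c+b\cdot h|\le Cr^{3/2}e^R$ inside $\mathcal K_x(0,r_2)$. So $x$ is bad.

At a bad point, (3.2) fails with $\epsilon=\frac14$ for all small $s$. The preceding paragraph therefore also shows that limits of bad points are bad. Hence we can choose $\mathcal N$ to contain no bad point, and property 2 follows by compactness. ∎

Call $(x,s)$ **admissible** if $x\in\mathcal N$, $r_x\le s$ and $0<s\le\min(s_{1/4},r_2/2)$. We consider families of functions $W=W_{x,s}$ on $\mathcal K_x(s,r_2)$, indexed by admissible pairs.

Such a family is **moderate** if it is a linear combination of finitely many fixed moderate functions, with uniformly bounded coefficients. It belongs to $\mathcal O^k$ if

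$$|\nabla^jW|\le C_{j,\epsilon}\,r^{k-j-\epsilon}e^{\epsilon R}\qquad\text{for all }j\ge0,\ \epsilon>0,$$

uniformly in $(x,s)$. Clearly $\mathcal O^k\cdot\mathcal O^l\subset\mathcal O^{k+l}$ and $\nabla\mathcal O^k\subset\mathcal O^{k-1}$. By (2.7),

$$\nabla^2u\in\mathcal O^0,\qquad(D^la)(\nabla u)\in\mathcal O^{-l}.\tag{3.3}$$

**Lemma 3.3.** *Let $W$ be a moderate family with $LW\in\mathcal O^{k-2}$, where $k\le2$ is an integer.*

1. *If $k\le0$, then $W\in\mathcal O^k$.*
2. *If $k=1$, then $W-c\in\mathcal O^1$ for some uniformly bounded $c=c_{x,s}$.*
3. *If $k=2$, then $W-c-b\cdot h\in\mathcal O^2$ for some uniformly bounded $c=c_{x,s}$ and $b=b_{x,s}$.*

*Proof.* Where $R\ge\frac12\ell(r)^2$, the weight $e^{\epsilon R}$ dominates every power of $1/r$. By moderateness, all the required bounds hold there, and also where $r\ge r_2/2$. Elsewhere, derivative bounds follow from the bound with $j=0$, by interior estimates at radius $cr\ell(r)^{-7}$ and (2.7). So it suffices to treat $j=0$.

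If $k\le0$ and $\nu$ is small compared with $\epsilon$, then $E=r^{k-\epsilon}e^{\nu\Psi}$ satisfies $r^2LE\le-\epsilon E/4$. The maximum principle gives part 1.

If $k=2$, use (3.2) to choose $(c,b)$ with $\Pi_s(W-c-b\cdot h)=0$. Proposition 3.1 gives, for every $\epsilon\in(0,1)$,

$$|W-c-b\cdot h|\le C_\epsilon(1+|c|+|b|)\,r^{2-\epsilon}e^{\epsilon R}.$$

It remains to bound $(c,b)$. Take $\epsilon=\frac12$ here, and apply (3.2) with exponent $\frac54$ at a scale $l\in[s,s_{1/4}]$ with $2l\le r_2$. We obtain

$$|c|+|b|\le C(l)+Cl^{1/4}(1+|c|+|b|).$$

Fix $l$ so small that the last term can be absorbed. This gives the bound when $s\le l$. When $s>l$, it follows directly from (3.2) at scale $s$.

If $k=1$, let $c$ be the mean of $W$ over $D_s$. Proposition 3.1 gives $|W-c|\le C_\epsilon(1+|c|)r^{1-\epsilon}e^{\epsilon R}$. Evaluating at a fixed small scale bounds $c$ in the same way. ∎

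### 3.2. A Family of Formal Solutions

The higher-order terms of a formal perturbation of $u$ have sources that need not be integrable near the singular set. Corollary 2.7 allows us to solve the corresponding equations on all cones simultaneously.

**Lemma 3.4.** *For every moderate function $F$ there is a moderate function $w$ such that $Lw=F$ on an open set containing all the cones $\mathcal K_x(r_x,r_1)$.*

*Proof.* We may assume that $F$ vanishes near $\partial\Omega$. Put $s_j=2^{-j}$. Using partitions of unity in $\rho$ and in $u$, write $F=\sum_{j\ge0}\sum_{i\in\mathbb Z}F_{ji}$, where $F_{ji}$ is supported in

$$\{C^{-1}s_j^2\le\rho\le Cs_j^2,\quad|u/s_j^2-i|\le1\}.$$

Each derivative of $F_{ji}$ is bounded by a power of $1/s_j$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Put

$$w_{ji}=-\chi(u/s_j^2-i)\,\mathsf GF_{ji},\qquad e_{ji}=s_j^{-2}\chi'(u/s_j^2-i)\,\mathsf GF_{ji}.$$

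Then $Lw_{ji}=F_{ji}+e_{ji}$. For each $j$, at most five indices $i$ contribute at a given point, and only diffusion times up to $4s_j^2$ are involved.

The sums $\sum w_{ji}$ and $e=\sum e_{ji}$ are moderate. Indeed, if $s_j\le c\rho(y)^2$, the support of $F_{ji}$ has distance at least $c\rho(y)$ from $y$. By (3.1) and interior estimates, these terms and their derivatives at $y$ are smaller than every power of $s_j$. The remaining terms are bounded by powers of $1/\rho(y)$.

Next we show that $e$ is bounded on the union of the cones. Let $y\in\mathcal K_x(r_x,r_1)$, let $j$ be large, and suppose $e_{ji}(y)\ne0$. Every point $y'$ of the support of $F_{ji}$ satisfies

$$s_j^2\le u(y)-u(y')\le4s_j^2.$$

Suppose such a point had $|y'-y|\le s_j\ell(s_j)^2$. Relative to $x$, it would then have $\max(r_x,s_j)\le r\le2r_1$ and $R\le2\ell(r)^2$. Corollary 2.7 would give $\rho(y')\ge s_j\ell(s_j)^{-7}$, contradicting $\rho(y')\le Cs_j^2$. Hence (3.1) yields

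$$|e_{ji}(y)|\le Cs_j^{-M}e^{-\ell(s_j)^2}$$

for a fixed $M$, and these bounds are summable.

Let $\psi$ be a compactly supported smooth function that equals the identity on an open interval containing the values of $e$ on the cones. Then $w=\sum w_{ji}+\mathsf G(\psi\circ e)$ is moderate and satisfies $Lw=F+e-\psi\circ e$. ∎

We now define a formal power series in $\lambda\in\mathbb R^n$,

$$\hat u(\,\cdot\,;\lambda)=u+\lambda\cdot h+\sum_{|\beta|\ge2}\lambda^\beta u_\beta.$$

The coefficient of $\lambda^\beta$ in $\mathcal M\hat u$ is $Lu_\beta$ plus a moderate expression in the terms of lower order. By Lemma 3.4, we can choose moderate functions $u_\beta$ inductively so that each coefficient of $\mathcal M\hat u$ vanishes near all the cones $\mathcal K_x(r_x,r_2)$, $x\in\mathcal N$. The series $\hat u$ does not depend on the base point.

In the next statement, $\hat u(x+q+\xi;\lambda)$ is also expanded formally in $q\in\mathbb R^n$.

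**Proposition 3.5.** *For every admissible $(x,s)$ there are formal power series $P(q)$, with values in $\mathbb R$, and $\Lambda(q),Q(q)$, with values in $\mathbb R^n$, such that $P(0)=u(x)$, $\Lambda(0)=0$, and*

$$\hat u\big(x+q+\xi;\Lambda(q)+b\big)=P(q)+Q(q)\cdot b+u_x(\xi)+\sum_{|\alpha|+|\beta|\ge1}q^\alpha b^\beta W_{\alpha\beta}(\xi)\tag{3.4}$$

*with $W_{\alpha\beta}\in\mathcal O^{2-|\beta|}$. Each coefficient of $P$, $Q$ and $\Lambda$ is bounded uniformly in $(x,s)$.*

Informally, the perturbation with $\lambda=\Lambda(q)$ is singular at the point $x+q$ at time $P(q)$.

*Proof.* Whatever series $P,Q,\Lambda$ we choose, the right side of (3.4) is a formal solution of (1.1) in the variable $\xi$. We argue by induction on $|\alpha|+|\beta|$.

The coefficient of $q^\alpha b^\beta$ in the equation expresses $LW_{\alpha\beta}$ as a linear combination of terms

$$(D^la)(\nabla u)[\nabla W_1,\dots,\nabla W_l]\cdot\nabla^2W_0.$$

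Here the $W_i$ are coefficients of lower total order whose indices add up to $(\alpha,\beta)$. Only $W_0$ may have index zero, in which case it is $u_x$. By (3.3) and the induction hypothesis, $LW_{\alpha\beta}\in\mathcal O^{-|\beta|}$.

The function $W_{\alpha\beta}$ is a moderate family that has already been determined, plus

$$\Lambda_\alpha\cdot h-P_\alpha\ \text{ if }\beta=0,\qquad-Q_\alpha\cdot\beta\ \text{ if }|\beta|=1,\qquad0\ \text{ if }|\beta|\ge2.$$

The coefficient $\Lambda_\alpha$ enters no other term of total order at most $|\alpha|$. Lemma 3.3 provides bounded choices of the new coefficients for which $W_{\alpha\beta}\in\mathcal O^{2-|\beta|}$. ∎

## 4. Smooth Model and Łojasiewicz Inequality

In this section we prove the three theorems. We first show that the series at different base points are compatible and describe $u$. We then glue their truncations, and finally apply a result on formal power series.

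### 4.1. Polynomial Models

From now on, $P,Q,\Lambda$ denote the truncations at degree $N$ of the series attached to an admissible pair $(x,s)$. For $y,\lambda\in\mathbb R^n$, put

$$q=y-x,\qquad b=\lambda-\Lambda(q),\qquad c=P(q)+Q(q)\cdot b.$$

Primed letters refer to a second admissible pair $(x',s')$ and a degree $N'$, with the same $y$ and $\lambda$.

**Proposition 4.1.** *For $0<\delta<\frac1{10}$ there is $N(\delta)$ with the following property. Let $N,N'\ge N(\delta)$, and let $\tau>0$ be sufficiently small, depending on $\delta,N,N'$. If*

$$s,\ s',\ |b'|\le\tau\qquad\text{and}\qquad|q|,\ |q'|\le\tau^\delta,$$

*then $|b|\le\tau^{1-\delta}$ and $|c-c'|\le\tau^{2-\delta}$.*

*Proof.* Write $F_1\lesssim F_2$ if $F_1\le C_\epsilon\tau^{-\epsilon}F_2$ for every $\epsilon>0$. Constants may depend on $\delta,N,N'$.

Fix $k\ge1$ so that $E=r^{-k}e^\Psi$ satisfies $r^2LE\le-2E$. Put $K=k+3$, and choose $N(\delta)\ge4(K+2)/\delta^2$. Define

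$$U(\xi)=c+u_x(\xi)+\sum_{1\le|\alpha|+|\beta|\le N}q^\alpha b^\beta W_{\alpha\beta}(\xi),$$

and define $U'$ in the same way. Put

$$\sigma=\max(|b|,\tau)\le C\tau^\delta,\qquad r_-=\sigma^{1-\delta/4},\qquad r_+=\tau^\vartheta,$$

where $\vartheta\in(0,\delta/4)$ is fixed in Step 2. We compare $U$ and $U'$ on

$$\mathcal D=\{\xi:\ r_-/2\le r\le r_+,\ R\le K\log(1/\tau)\},$$

where $r$ and $R$ refer to $x$. For small $\tau$, this set lies in $\mathcal K_x(s,r_2)$. On it, $\sigma/r\le C\tau^{\delta^2/4}$, and the losses $r^{-\epsilon}e^{\epsilon R}$ are arbitrarily small powers of $1/\tau$.

*Step 1: both functions are approximate solutions close to $u_x$.* By (2.5),

$$|u_{x'}-u_x|\lesssim\tau^\delta r^2+\tau r\tag{4.1}$$

on $\mathcal D$, and on the ball of radius $r$ around each of its points. In particular, the values of $r$ relative to $x$ and to $x'$ have ratio $1+o(1)$. So $\mathcal D$ also lies in the cone of $x'$. Proposition 3.5 gives

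$$|\nabla^j(U-c-u_x)|\lesssim(\tau^\delta+|b|/r)\,r^{2-j},\tag{4.2}$$

and likewise for $U'$.

Interpolate (4.1) with Theorem 2.1(2) and (2.7). Together with (4.2), this shows that for some $\kappa>0$ and $j\le2$,

$$|\nabla^j(U-c-u_x)|+|\nabla^j(U'-c'-u_x)|\le\tau^\kappa r^{2-j}.\tag{4.3}$$

The Taylor polynomial of degree $N$ of $\mathcal MU$ in $(q,b)$ vanishes. Taylor's theorem in the variables $(q,b/r)$ therefore gives $|\mathcal MU|\lesssim(\tau^\delta+\sigma/r)^{N+1}$. The same argument applies to $U'$, so

$$|\mathcal MU|+|\mathcal MU'|\le\tau^K\qquad\text{on }\mathcal D.$$

*Step 2: they nearly agree where $r=r_+$.* Let $\hat u^N$ be the truncation of $\hat u$ at degree $N$. By (3.4), $U(\xi)$ and $\hat u^N(x+q+\xi;\Lambda(q)+b)$ have the same $N$-jet at $(q,b)=0$.

Where $r=r_+$, we have $|q|\ll\rho$, and the coefficients of $\hat u$ are moderate. So the two functions differ there by at most $C\tau^{\delta(N+1)}r_+^{-M}$, with $M=M(N,N')$. The analogous bound holds for $U'(\xi)-\hat u^{N'}(y+\xi;\lambda)$. A bound with $\min(N,N')$ in place of $N$ holds for $\hat u^N-\hat u^{N'}$, since $|\lambda|\le C\tau^\delta$.

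Choose $\vartheta$ with $\vartheta M\le1$. Then $|U-U'|\le\tau^K$ where $r=r_+$.

*Step 3: the maximum principle.* The difference $w=U-U'$ satisfies $|\tilde Lw|\le\tau^K$, where

$$\tilde L\psi=a(\nabla U)\cdot\nabla^2\psi+\int_0^1Da(\nabla U'+\theta\nabla w)[\nabla\psi]\cdot\nabla^2U'\,d\theta.$$

By (4.3) and (2.7), the second-order coefficients of $\tilde L-L$ are $\lesssim\tau^\kappa$, and the first-order coefficients are $\lesssim\tau^\kappa/r$. Also $|\nabla^jE|\lesssim r^{-j}E$ for $j\le2$. Hence, for small $\tau$,

$$\tilde LE\le-E,\qquad\tilde LU\le-\tfrac12.$$

Since $a(\nabla U)\nabla U=0$, the function $(c-r_-^2-U)^{-1}$ is a supersolution of $\tilde L$ wherever it is positive.

On $\mathcal D\cap\{U<c-r_-^2\}$, compare $\pm w$ with

$$C\tau^KE+\eta\,(c-r_-^2-U)^{-1},\qquad\eta>0.$$

By (4.3), this domain stays away from $r=r_-/2$. The comparison function dominates $|w|$ on each part of its boundary:

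- where $r=r_+$, by Step 2;
- where $R=K\log(1/\tau)$, because $w$ is bounded and $E\ge C^{-1}\tau^{-K}$;
- near $U=c-r_-^2$, because it tends to infinity.

Letting $\eta\to0$ and using $r\ge\tau$, we obtain

$$|U-U'|\le C\tau^3e^R\qquad\text{on }\mathcal D\cap\{r\ge2r_-\}.\tag{4.4}$$

*Step 4: the linear term.* Put $l=2r_-$. On $D_l$, Proposition 3.5 and (4.1) give

$$|U-c-u_x-b\cdot(h-Q(0))|\lesssim\tau^\delta l^2+\sigma^2,\qquad|U'-c'-u_x|\lesssim\tau^\delta l^2+\tau l.$$

Subtract these, use (4.4), and apply (3.2) at scale $l$. This yields

$$|b|\lesssim\tau^\delta l+\tau+\sigma^2/l\le\tau+C\big(\tau^{3\delta/4}+\tau^{\delta^2/4}\big)\sigma.$$

Since $\sigma=\max(|b|,\tau)$, the last term can be absorbed, and $\sigma\lesssim\tau$. Finally, (4.3) and (4.4) give $|c-c'|\le Cl^2\lesssim\tau^{2-\delta/2}$. ∎

Define the polynomials

$$f_{x,s}(y)=P(q)-Q(q)\cdot\Lambda(q),\qquad g_{x,s}(y)=|\Lambda(q)|^2+s^2,\qquad q=y-x.$$

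**Proposition 4.2.** *Let $N,N'\ge N(\delta)$, let $s$ be sufficiently small depending on $\delta,N,N'$, and let $|y-x|\le s^\delta$.*

1. *If $s'\le s$ and $|y-x'|\le s^\delta$, then*
$$|f_{x,s}(y)-f_{x',s'}(y)|+|g_{x,s}(y)-g_{x',s'}(y)|\le s^{1/4}.$$
2. *If $y\in\mathcal N$ and $\tau=\max(s,r_y)$, then*
$$|f_{x,s}(y)-u(y)|\le\tau^{2-\delta},\qquad\tfrac12\tau^{2+2\delta}\le g_{x,s}(y)\le2\tau^{2-2\delta}.$$

*Proof.* (1) Evaluate unprimed polynomials at $q$ and primed ones at $q'$. Proposition 4.1 with $\lambda=\Lambda'$ and $\tau=s$ gives

$$|\Lambda-\Lambda'|+|P-P'|\le Cs^{1-\delta}.$$

Applying it again with $\lambda=\Lambda'+s^{1/2}e_i$ and $\tau=s^{1/2}$ gives $|Q-Q'|\le Cs^{1/2-\delta}$. All these polynomials are bounded at the points in question, so (1) follows.

(2) The number $\tau$ is small because $\rho(y)\le Cs^\delta$. Apply Proposition 4.1 with $(x',s')=(y,\tau)$ and $\lambda=0$. Then

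$$q'=b'=0,\qquad U'=u(y+\cdot),\qquad c'=u(y),\qquad b=-\Lambda(q),\qquad c=f_{x,s}(y).$$

This proves both upper bounds.

Suppose the lower bound fails. Then $s+|b|\le\tau^{1+\delta}$, so $\tau=r_y$ and $r_-=\tau^{1-\delta/4}$. By (4.2) and (4.4),

$$|u(y+\xi)-c-u_x(\xi)|\lesssim\tau^\delta r^2\tag{4.5}$$

wherever $2r_-\le r\le r_+$ and $R$ is bounded.

Let $\omega(l)=\operatorname{osc}_{B_l}(u_y-u_x)$, and fix a small $\eta>0$. For $r_-\le l\le r_+$, Theorem 2.1(3) and compactness show that $r$ is comparable to $l$ on $\bar B_{2l}\cap\{|\nabla u_x|\ge\eta l\}$. By (2.5), $\omega(2l)/l^2$ tends to zero with $\tau$. Lemma 2.4 at scale $l$, together with (4.5), therefore gives

$$\omega(l)\le C_\epsilon\tau^{\delta-\epsilon}l^2+2^{-10}\omega(2l)\qquad\text{for }Cr_-\le l\le r_+/C.$$

Iterating, we find

$$\omega(Cr_-)\le C_\epsilon\tau^{\delta-\epsilon}r_-^2+C(r_-/r_+)^{10}\le\tau^{2+\delta/3}.$$

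On the other hand, $\rho(x)\le s\ll\rho(y)$. The gradient of $u_y-u_x$ at the origin thus has length at least $\rho(y)/2$. The $C^{1,1}$ bound then gives

$$\omega(Cr_-)\ge C^{-1}\rho(y)^2=C^{-1}\tau^2\ell(\tau)^{-14}.$$

For small $\tau$ this is a contradiction. ∎

### 4.2. Gluing

*Proof of Theorem 1.1.* The inequalities (1.3) are preserved under convex combinations. Away from the singular set we can take $f=u$ and $g=\rho^2$. By a partition of unity, it suffices to construct $f$ and $g$ near the singular point $p$. We use a construction of Whitney type.

Put

$$d_j=4^{-j},\qquad s_j=d_j^{M_j},\qquad\delta_j=\frac1{2M_j},\qquad N_j=N(\delta_j).$$

Here $M_j\ge6$ is a nondecreasing sequence of integers tending to infinity, with $M_{j+1}\le M_j+1$. We may assume that $N_j$ is nondecreasing. Choose $M_j$ to grow so slowly that, for all $j\ge j_0$:

- Proposition 4.2 applies with $\delta_j$, $N_j$, $N_{j+1}$ and $s=s_j$;
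- $N_{j+1}\le j$.

Increase $j_0$ so that $5d_j\le d_j^{1/2}=s_j^{\delta_j}$ for $j\ge j_0$, and $B_{d_{j_0}}(p)\subset\mathcal N$.

Let $Z_j=\{x\in\mathcal N:r_x\le s_j\}$, and let $\{x_{ji}\}_i$ be a maximal $d_j$-separated subset. Choose smooth functions $\varphi_{ji}\ge0$, supported in $B_{3d_j}(x_{ji})$, with $|\nabla^m\varphi_{ji}|\le C_md_j^{-m}$. We require that $\chi_j=\sum_i\varphi_{ji}$ be at most $1$, and equal to $1$ on the $d_j$-neighborhood of $Z_j$. Then $\chi_j=1$ on the support of $\chi_{j+1}$.

Let $f_{ji}=f_{x_{ji},s_j}$, formed with truncation degree $N_j$. On $B_{d_{j_0}}(p)$, define

$$f_{j_0}=\sum_i\varphi_{j_0i}f_{j_0i},\qquad f_{j+1}=(1-\chi_{j+1})f_j+\sum_i\varphi_{j+1,i}f_{j+1,i}.$$

Then

$$f_{j+1}-f_j=\sum_{i,i'}\varphi_{j+1,i}\,\varphi_{ji'}\,(f_{j+1,i}-f_{ji'}).$$

In each nonzero term, the polynomial in parentheses has degree at most $2j$. By Proposition 4.2(1), it is bounded by $s_j^{1/4}$ on $B_{d_j}(x_{j+1,i})$. Markov's inequality and bounded overlap give

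$$\|f_{j+1}-f_j\|_{C^m}\le C_m\,j^{2m}\,d_j^{M_j/4-m}.$$

This is summable for every $m$. Hence $f_j$ converges to a $C^\infty$ function $f$. Construct $g$ from the polynomials $g_{x,s}$ in the same way.

It remains to verify (1.3). If $\chi_j(y)>0$ for all $j$, then $y$ is critical, and Proposition 4.2(2) gives $f(y)=u(y)$ and $g(y)=0$.

Otherwise, let $J$ be the last index with $\chi_J(y)>0$. Then $f(y)$ and $g(y)$ are convex combinations of polynomial models of levels $J-1$ and $J$ (only level $J$ if $J=j_0$). Proposition 4.2(2) applies to each of these models. Since $y\notin Z_{J+1}$, we have $r_y>s_{J+1}$. In particular, $J\to\infty$ as $\rho(y)\to0$.

Now $\log s_{J-1}/\log s_{J+1}\to1$ and $\delta_J\to0$. The numbers $\tau$ in Proposition 4.2(2) are therefore $\rho(y)^{1+o(1)}$, and

$$|f(y)-u(y)|\le\rho(y)^{2-o(1)},\qquad g(y)=\rho(y)^{2+o(1)}\qquad\text{as }\rho(y)\to0.$$

Where $\rho$ is bounded below, $J$ is bounded and $g\ge s_J^2$. This proves (1.3).

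Finally, let $y$ be a regular point with $\rho(y)$ small. On $B_{\rho(y)}(y)$ we have $|u-f|\le C_\epsilon\rho(y)^{2-\epsilon}$, and the Hessian of $u-f$ is bounded. Interpolation gives $|\nabla f(y)|\le C_\epsilon\rho(y)^{1-\epsilon}$. This extends to critical points by continuity. ∎

**Remark 4.3.** Neither part of (1.3) holds in general with $\epsilon=0$. Consider a rotationally symmetric flow with a nondegenerate neck at the origin at time $0$, and restrict $u$ to the axis, with coordinate $z$. There $|\nabla u|=|u'|=o(|z|)$, while $|u'|\ge c|z|/\ell(|z|)$ by [FHW, Theorem 1.1(ii)]. So no smooth function is comparable to $|u'|^2$.

If $|u-f|\le C|u'|^2$, then $f=O(|z|^3)$ on the axis, and hence $|u|\le C|u'|^2$. Integration gives $|u|\ge cz^2$, which contradicts $u'=o(|z|)$.

### 4.3. Łojasiewicz Inequality and Blow-Up Rate

Theorem 1.2 follows from Theorem 1.1 and the formal version of the classical gradient inequality. The latter is a standard consequence of the theory of integral closure, and we include the derivation.

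**Lemma 4.4.** *Let $f$ be smooth near $0$, with $f(0)=0$ and $\nabla f(0)=0$. There is an integer $k\ge1$ such that, for every $N$,*

$$|f|\le C|\nabla f|^{1+1/k}+C_N|x|^N\qquad\text{near }0.$$

*Proof.* Let $\hat f\in\mathcal A=\mathbb C[[x_1,\dots,x_n]]$ be the Taylor series of $f$. We may assume $\hat f\ne0$. Let $J$ be the ideal generated by its partial derivatives. We use three facts.

- **(a)** Over a field of characteristic zero, a formal power series $F(X)$ without constant term is integral over the ideal $(X_i\,\partial F/\partial X_i)_i$ [HS, §7.1].
- **(b)** There are finitely many discrete valuations, nonnegative on $\mathcal A$ and positive on $J$, such that an element is integral over $J^m$ exactly when each of its values is at least $m$ times the corresponding value of $J$. These are the Rees valuations [HS, Chapter 10].
- **(c)** For a prime $\mathfrak p\subset\mathcal A$ of height $e$, the Jacobian matrix of a set of generators has rank $e$ modulo $\mathfrak p$ [M, §30].

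Let $\operatorname{val}$ be a Rees valuation, with center $\mathfrak p\supset J$. By (a), $\hat f\in\mathfrak p$. By (c), after reordering the variables, there are $X_1,\dots,X_e\in\mathfrak p$ such that $(\partial_iX_j)_{i,j\le e}$ is invertible over $\mathcal A_{\mathfrak p}$. They form a regular system of parameters.

There are unique $\mathcal A_{\mathfrak p}$-linear combinations $D_i$ of $\partial_1,\dots,\partial_e$ with $D_iX_j=\delta_{ij}$, and these commute. Their joint kernel in the completion of $\mathcal A_{\mathfrak p}$ is a coefficient field. So this completion is a power series ring in $X$, with $D_i=\partial/\partial X_i$.

By (a), $\hat f$ is integral over $\mathfrak pJ$ in the completion. By faithful flatness, the same holds in $\mathcal A_{\mathfrak p}$. Hence $\operatorname{val}(\hat f)>\operatorname{val}(J)$.

By (b), $\hat f^k$ is integral over $J^{k+1}$ for some $k$. Lift the coefficients of an equation of integral dependence to smooth functions by Borel's lemma. For some $d$ and every $N$, this gives

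$$|f|^{kd}\le C\sum_{i=1}^d|\nabla f|^{(k+1)i}|f|^{k(d-i)}+C_N|x|^N.$$

Young's inequality completes the proof. ∎

*Proof of Theorem 1.2.* Translate so that $p=0$ and $u(p)=0$. By Theorem 1.1 with small $\epsilon$, and by Lemma 4.4,

$$|u|\le|f|+C\rho^{3/2}\le C\rho^{1+1/(2k)}+C_N|x|^N.$$

This is (1.4) with $\theta=2k/(2k+1)$. ∎

*Proof of Theorem 1.3.* Again let $p=0$ and $T=0$. By (1.4) and (1.5), $|u|^\theta\le C\rho+C|u|$. Near $0$ the last term can be absorbed, which gives (1.2). Then (1.5) yields $\rho\ge c|x|^M$, so $p$ is isolated.

Replacing $f$ and $g$ by Taylor polynomials of degree at least $3M$ changes them by $O(\rho^3)$. We may therefore assume that they are polynomials and satisfy (1.3) on a small ball $\bar B_\varrho$. For $\sigma>0$, put

$$m(\sigma)=\min\{g(x):x\in\bar B_\varrho,\ f(x)=-\sigma\}.$$

This function is positive and semialgebraic where it is defined. For small $\sigma$, either the set is empty, or $m(\sigma)\sim c\sigma^{2\theta_*}$ with $\theta_*$ rational [BCR]. Put $\theta_p=\frac12$ in the first case and $\theta_p=\max(\theta_*,\frac12)$ in the second.

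For the upper bound on $H$, fix $\eta>0$. Suppose there were points with $u=-\sigma$ and $\rho\le\sigma^{\theta_p+\eta}$, for a sequence $\sigma\to0$. By (1.3), they would satisfy $f=-\sigma(1+o(1))$ and $g=o(\sigma^{2\theta_p})$. This contradicts the definition of $\theta_p$.

For the lower bound, the form of $\nabla^2u(0)$ provides points of $\Sigma_{-\sigma}\cap B_\varrho$ with $H\ge c\sigma^{-1/2}$. If $\theta_p>\frac12$, choose a semialgebraic curve of minimizers $x(\sigma)$, which is continuous for small $\sigma>0$. Along it, (1.3) gives

$$\rho=\sigma^{\theta_p+o(1)},\qquad u=-\sigma(1+o(1)).$$

By the intermediate value theorem, this curve meets $\Sigma_t$ for every $t<0$ close to $0$. This proves the asserted rate. Finally, $\theta_p<1$ by (1.2). ∎
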